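\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\res}{\mathord{\upharpoonright}}
\newcommand{\sm}{\setminus}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\LL}{\mathcal{L}}

\title{Strongly maximal matchings in infinite matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 05B35. Secondary 03E05, 05C63, 05C70.}

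\begin{document}

\begin{abstract}
Given a family of disjoint pairs in a finitary matroid, a matching is a subfamily whose union is independent. A matching $I$ is strongly maximal if $|F\sm I|\le |I\sm F|$ for every matching $F$. Nash-Williams' Matroid Intersection Conjecture and Aharoni's theorem on matchings in infinite graphs assert the existence of such a matching in two special cases.

We prove that a strongly maximal matching always exists. The cardinality is arbitrary and the matroid need not be representable. No efficiently verifiable min-max formula is available in this generality even for finite matroids, and the proof uses none.
\end{abstract}
\maketitle

\section{Introduction}

A matching $I$ of a graph is \emph{strongly maximal} if $|F\sm I|\le|I\sm F|$ for every matching $F$. Aharoni proved that such a matching exists in every bipartite graph \cite{A84}, which is the infinite version of K\"onig's theorem, and later that it exists in every graph \cite{A88}. The bipartite case has a well-known matroidal counterpart.

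\begin{conjecture}[Nash-Williams, see \cite{AZ}]\label{conj}
Any two finitary matroids $M_1,M_2$ on a set $E$ have a common independent set $I$ for which there is a partition $E=E_1\cup E_2$ such that $I\cap E_i$ spans $E_i$ in $M_i$ for $i=1,2$.
\end{conjecture}

By \cite{ACF}, this implies the infinite Menger theorem of Aharoni and Berger \cite{AB}. Jo\'o proved the countable case \cite{J21}. Towards the general case, he showed that the associated Hall-type condition allows every finite set to be spanned \cite{J23}, and he extended Aharoni's method of popular vertices to matroids \cite{J25}. A proof of Conjecture~\ref{conj} by nonstandard analysis is claimed in the preprint \cite{Al}, which we do not use. A counterexample for non-finitary matroids is announced in \cite{OA}.

In finite combinatorics, graph matching and matroid intersection are both instances of \emph{matroid matching}, also known as matroid parity \cite[Chapter 11]{LP}. A \emph{$2$-polymatroid} is a pair $M=(E,r)$, where $r$ is an increasing, submodular, integer-valued function on the finite subsets of $E$ with $r(\emptyset)=0$ and $r(\{e\})\le2$ for $e\in E$. A \emph{matching} is a set $I\subseteq E$ with $r(A)=2|A|$ for every finite $A\subseteq I$. The standard example is a family $E$ of pairs in a finitary matroid, with $r(A)$ the rank of $\bigcup A$. Free matroids give matchings in graphs, while $r=r_{M_1}+r_{M_2}$ gives common independent sets. Our main result settles the infinite problem in this generality.

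\begin{theorem}\label{thm:main}
Every $2$-polymatroid, of any cardinality, has a strongly maximal matching.
\end{theorem}

\begin{corollary}\label{cor:MIC}
Conjecture~\ref{conj} is true.
\end{corollary}

As usual in this area, we pass through a Hall-type statement. Hindrances in $2$-polymatroids are defined in Subsection~\ref{ss:waves}.

\begin{theorem}\label{thm:hall}
Every unhindered $2$-polymatroid has a spanning matching.
\end{theorem}

There are two main difficulties. First, Lov\'asz's min-max theorem for linear matroids \cite{L80} fails for general ones, where the finite problem needs exponentially many oracle calls \cite{JK,L81}. So there is no dual object to construct. We work instead with the function $r(A)-|A|$ and its behaviour under changes of a single element. Second, spanning one element may take many pairs, and these must be chosen without spoiling later choices. We do not show that a finite choice can keep the rest unhindered. We show that it can be cut into finitely many layers, by elementary submodels of various sizes, so that each layer behaves well on its own.

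Several ideas come from earlier work. Waves and hindrances are adapted from \cite{PS,A84,AZ,AB}. Subsection~\ref{ss:finite} proves a counterpart of the main result of \cite{J23}, and its idea of keeping the region of reachable exchanges fixed appears in \cite{J21}. Subsection~\ref{ss:pop} develops the popularity matroid of \cite{J25}. On the set-theoretic side we use approachable models \cite{FMS}, a variant of Davies' trees \cite{D}, and finite chains of models reminiscent of those in \cite{N}. Forcing appears once, as a tool; the results are theorems of ZFC.

Section~\ref{sec:not} fixes the notation. Section~\ref{sec:prep} contains three preparatory results, Propositions~\ref{prop:robust}, \ref{prop:finite} and~\ref{prop:model}. They are combined in Section~\ref{sec:proof}.

\section{Notation and Preliminaries}\label{sec:not}

\subsection{Set theory}
We refer to \cite{Jech} for clubs, elementary submodels and forcing. Given an ultrafilter, ``most'' means ``all members of some set in the ultrafilter''.

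Fix an infinite cardinal $\kappa$. All ground sets will be subsets of $\kappa$. Let $\HH=H(\theta)$ for a sufficiently large regular $\theta$. A \emph{model} is an $N\prec\HH$ with $\kappa\in N$, $|N|\le\kappa$ and $|N|\subseteq N$. Its \emph{type} $\mu(N)$ is the least ordinal in $N$ that is not a subset of $N$. It is a regular cardinal with $|N|<\mu(N)\le\kappa^+$, and every element of $N$ of size less than $\mu(N)$ is a subset of $N$. In particular, for models $N'$ and $N$,
\begin{equation}\label{eq:sub}
N'\in N\text{ and }\mu(N')\le\mu(N)\quad\text{imply}\quad N'\subseteq N.
\end{equation}
The models of type $\omega_1$ are the countable ones, and those of type $\kappa^+$ include $\kappa$. A model $N$ is \emph{approachable} if it is the union of an increasing sequence of sets, of limit length, whose proper initial segments belong to $N$. Countable models are approachable.

\subsection{Polymatroids}
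From now on \emph{polymatroid} means $2$-polymatroid, $M=(E,r)$ is a polymatroid, and the elements of $E$ are \emph{lines}. We write $F+e$ and $F-e$ for adding and removing a line. For finite $A\subseteq E$ and arbitrary $S\subseteq E$ let
\[
r(A\mid S)=\min\{r(A\cup S_0)-r(S_0): S_0\subseteq S\text{ finite}\},\qquad n(A\mid S)=2|A|-r(A\mid S).
\]
We call $n(A)=n(A\mid\emptyset)$ the \emph{nullity} of $A$. The number $r(A\mid S)$ decreases as $S$ grows, and $r(A\cup B\mid S)=r(A\mid S)+r(B\mid S\cup A)$. A set $S$ \emph{spans} $e$ if $r(e\mid S)=0$, and it is \emph{spanning} if it spans every line. Its \emph{corank} is $\sup_A r(A\mid S)$. The \emph{contraction} $M/S=(E,r(\cdot\mid S))$ keeps the ground set, and its matchings are the \emph{matchings over $S$}. The restriction to $E'$ is $M\res E'$.

A polymatroid $(E,r')$ is a \emph{quotient} of $M$ if $r-r'$ is increasing, that is, if always $r'(A\mid S)\le r(A\mid S)$. We say $M'$ is \emph{between} $M$ and $M''$ if it is a quotient of $M$ and has $M''$ as a quotient. Two polymatroids are \emph{adjacent} if one is a quotient of the other and their rank functions differ by at most $1$.

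Sets $A$ and $B$ are \emph{skew over} $S$, written $A\perp_S B$, if $r(A_0\mid S\cup B)=r(A_0\mid S)$ for all finite $A_0\subseteq A$. This relation is symmetric. We use without comment that $A\perp_S B\cup C$ holds if and only if $A\perp_SB$ and $A\perp_{S\cup B}C$. A \emph{root} of a finite set $A$ in $X$ over $S$ is a finite $Z\subseteq X$ with $A\perp_{S\cup Z}X$. Roots always exist, and we omit $S$ if it is empty.

A set $X$ is \emph{closed for} $S$ if $S\perp_{S\cap X}X$. If $N$ is a model with $M,S\in N$, then $N\cap E$ is closed for $S$. If $X$ is closed for a matching $J$, then $J\sm X$ is a matching over $X$. If $X$ is closed for a spanning set $S$, then $S\cap X$ spans $X$.

A line $e\in F$ is \emph{free} in $F$ if $r(e\mid F-e)=2$, and \emph{dependent} in $F$ otherwise. Any set of free lines is a matching over the rest of $F$. Hence dependent lines stay dependent when free lines are deleted. If $F$ is a matching and $r(e\mid F)=1$, then the dependent lines of $F+e$ form a finite set $C$, its \emph{circuit}. For $m\in C$ we have $r(m\mid C-m)=r(m\mid F+e-m)=1$, and $F+e-m$ is a matching.

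Put $\varphi(A)=r(A)-|A|=|A|-n(A)$. We write $F\approx G$ if $F\sd G$ is finite. In this case, for $h\in\{r,n,\varphi,|\cdot|\}$, the number $h(F\cap U)-h(G\cap U)$ is the same for all sufficiently large finite $U$. We denote it by $h(F)-h(G)$, and read inequalities between $h(F)$ and $h(G)$ accordingly. For instance, $\varphi(F+e)-\varphi(F)=r(e\mid F)-1$ for $e\notin F$.

\section{Preparations}\label{sec:prep}

\subsection{Waves and hindrances}\label{ss:waves}

\begin{definition}
A \emph{wave} is a pair $(W,I)$ with $I\subseteq W\subseteq E$ such that
\[
\varphi(F\cup Y)\le\varphi(I\cup Y)\qquad\text{whenever }I\approx F\subseteq W\text{ and }Y\subseteq E\sm W.
\]
Its \emph{remainder} is $(M/I)\res(E\sm W)$. It is a \emph{hindrance} if $I$ is a matching and $I\cup(E\sm W)$ is not spanning. The polymatroid is \emph{unhindered} if it has no hindrance, and \emph{loose} if it has no wave with $W\ne\emptyset$.
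\end{definition}

We call $Y$ the \emph{context}; it suffices to check finite contexts. Loose polymatroids are unhindered. The contexts $\emptyset$ and $O=E\sm W$ show that for a wave $(W,I)$,
\begin{equation}\label{eq:wave}
r(F\cup O)\le r(I\cup O)\quad\text{if $I$ and $F$ are matchings with }I\approx F\subseteq W.
\end{equation}
A wave $(W',I')$ \emph{extends} $(W,I)$ if $W\subseteq W'$ and $I'\cap W=I$. A \emph{maximal wave} is one that is maximal under extension among the waves whose second component is a matching.

\begin{lemma}\label{lem:waves}
\begin{enumerate}[label=(\alph*)]
\item The union of a wave and a wave of its remainder is a wave. So is the union of a chain of waves.
\item If $(W,I)$ is a wave and $I_0$ is a maximal matching in $I$, then $(W,I_0)$ is a wave.
\item Every wave $(W,I)$ in which $I$ is a matching extends to a maximal wave. The remainder of a maximal wave is loose.
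\end{enumerate}
\end{lemma}
\begin{proof}
For (a), apply the two wave inequalities one after the other. In a chain, a finite change takes place within one member.

For (b), every $m\in I\sm I_0$ has $r(m\mid I_0)\le1\le r(m\mid(I-m)\cup(E\sm W))$. So adding finitely many such lines to $I_0$ does not change $\varphi$ in any context. Given $F\approx I_0$ and a context $Y$, choose $I_1\approx I_0$ with $I_0\cup(F\cap I)\subseteq I_1\subseteq I$ and $F\sm I\perp_{I_1\cup Y}I$. With $F'=F\cup(I\sm I_1)$ we have
\begin{align*}
r(F\cup Y)-r(I_1\cup Y)&=r(F\sm I\mid I_1\cup Y)-r(I_1\sm F\mid F\cup Y)\\
&\le r(F\sm I\mid I\cup Y)-r(I_1\sm F\mid F'\cup Y)=r(F'\cup Y)-r(I\cup Y).
\end{align*}
Hence $\varphi(F\cup Y)-\varphi(I_0\cup Y)\le\varphi(F'\cup Y)-\varphi(I\cup Y)\le0$.

Part (c) follows from (a), (b) and Zorn's lemma.
\end{proof}

\begin{definition}
$M$ is \emph{good} if there are a matching $J$ and a set $E'$ such that $J\cup E'$ is spanning and $(M/J)\res E'$ is unhindered.
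\end{definition}

The notion does not change if ``unhindered'' is replaced here by ``good'', or, by Lemma~\ref{lem:waves}(c), by ``loose''.

\begin{lemma}\label{lem:closed}
Let $(W,I)$ be a wave, let $O=E\sm W$, and let $X$ be closed for $I\cup O$.
\begin{enumerate}[label=(\alph*)]
\item For every finite $Z\subseteq X$ there is a finite $D\subseteq W\cap X$ such that $(W,I\cup D)$ is a wave and $((I\cup O)\cap X)\cup D$ spans $Z$.
\item $(W,I\sm X)$ is a wave of $M/X$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Go through $Z$, and put a line into $D$ if $I\cup O$ and the lines already chosen do not span it. Adding such a line does not decrease $\varphi$ in any context. In the end $I\cup O\cup D$ spans $Z$, and closedness applies.

(b) Let $I\sm X\approx F\subseteq W$ and $Y\subseteq O$. Lines of $X$ have rank $0$ in $M/X$, so we may assume $F\cap X=\emptyset$. Take $D$ from (a) for a sufficiently large $Z$. Then comparing $F$ with $I\sm X$ in $M/X$ in the context $Y$ is the same as comparing $F\cup(I\cap X)\cup D$ with $I\cup D$ in $M$ in the context $Y\cup(O\cap X)$.
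\end{proof}

\subsection{Tight families}

The following objects replace alternating forests. Let $\CC$ be a family of subsets of a nonempty set $R\subseteq E$. A line $e$ is \emph{movable at} $F\in\CC$ if $F\sd\{e\}\in\CC$. Suppose that any two members of $\CC$ are joined by a finite walk of such moves, and that every line of $R$ is movable somewhere. We call $\CC$ a \emph{tight family on} $R$ if, whenever $e$ is movable at $F$:
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} if $e\notin F$, then $e$ is not spanned by $F$ together with all lines of $E$ that are not movable at $F$;
\item\label{T2} if $e\in F$, then $e$ is dependent in the set of lines of $F$ that are movable at $F$.
\end{enumerate}
It is \emph{simple} if each member is of one of two kinds. A \emph{lower} member is a matching $F$ at which the movable lines are those not spanned by $F\cup(E\sm R)$. An \emph{upper} member is a set $F+e$, with $F$ a lower member and $r(e\mid F)=1$, at which the movable lines are those of its circuit.

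\begin{lemma}\label{lem:tight}
If $\CC$ is a tight family on $R$, then $(R,F)$ is a wave for every $F\in\CC$, and $M$ has a hindrance.
\end{lemma}
\begin{proof}
Fix a context $Y$. By \ref{T1} and \ref{T2}, $\varphi(F\cup Y)$ is constant on $\CC$. Suppose $\varphi(G\cup Y)>\varphi(F\cup Y)$, where $F\in\CC$ and $F\approx G\subseteq R$. Choose the pair with $|F\sd G|$ minimal. Subject to that, minimize the length of a walk from $F$ to a member at which some line of $F\sd G$ is movable.

No line of $F\sd G$ is movable at $F$, so the walk starts by moving some $e\notin F\sd G$. If $e\notin F$, then $r(e\mid G\cup Y)\ge1$ by \ref{T1}. If $e\in F$, then all movable lines of $F$ lie in $G$, so $r(e\mid G-e)\le1$ by \ref{T2}. In both cases replacing $G$ by $G\sd\{e\}$ does not decrease $\varphi(G\cup Y)$. Thus $(F\sd\{e\},G\sd\{e\})$ contradicts our choice.

By \ref{T1}, $F\cup(E\sm R)$ is not spanning for some $F\in\CC$. Lemma~\ref{lem:waves}(b) turns $(R,F)$ into a hindrance.
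\end{proof}

\begin{lemma}\label{lem:exchange}
Let $I$ be a matching disjoint from $O\subseteq E$ such that $I\cup O$ is not spanning. Then at least one of the following holds.
\begin{enumerate}[label=(\roman*)]
\item There is a matching $I'\approx I$, disjoint from $O$, such that $r(I'\cup O)>r(I\cup O)$ and $(M/I')\res O$ is adjacent to $(M/I)\res O$.
\item There is a simple tight family on some $R\subseteq E\sm O$ that contains $I\cap R$.
\end{enumerate}
In particular, (i) holds if $M$ is unhindered, and (ii) holds if $(E\sm O,I)$ is a hindrance.
\end{lemma}
\begin{proof}
Starting from $F=I$, repeat the following step in all possible ways. Take a line $e$ not spanned by $F\cup O$. If $r(e\mid F)=2$, stop with $I'=F+e$. Otherwise remove a line $m$ of the circuit of $F+e$. If $(F+e-m)\cup O$ spans $m$, stop with $I'=F+e-m$. Otherwise continue with $F+e-m$.

For finite $A\subseteq O$ we have $r(A\mid F)-r(A\mid F+e)=r(e\mid F)-r(e\mid F\cup A)$. So an addition or removal at which we do not stop leaves the contraction unchanged on $O$, and one at which we stop gives an adjacent polymatroid. A completed step preserves $r(F\cup O)$. Hence stopping yields (i).

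If we never stop, let $R$ be the set of lines that are ever added or removed, and intersect all the sets met with $R$. Every circuit met lies in $R$. For every matching $F$ met, $F\cup O$ spans $E\sm R$. This gives (ii). The last sentence follows from Lemma~\ref{lem:tight} and \eqref{eq:wave}.
\end{proof}

\subsection{Robust sets}

\begin{lemma}\label{lem:adjacent}
A polymatroid $M_0=(E,r_0)$ adjacent to a loose polymatroid $M$ is unhindered.
\end{lemma}
\begin{proof}
Otherwise $M_0$ has a tight family $\CC$ on some $R$. The function $\varepsilon=|r-r_0|$ is increasing and $\{0,1\}$-valued; extend it to infinite sets by suprema. Suppose $r=r_0+\varepsilon$. If $\varepsilon(F)=1$ for some $F\in\CC$, then the wave $(R,F)$ of $M_0$ is a wave of $M$. If not, $\CC$ is tight in $M$. Suppose $r=r_0-\varepsilon$. If $\varepsilon(F\cup(E\sm R))=0$ for some $F\in\CC$, then $(R,F)$ is a wave of $M$. If not, $\CC$ is again tight in $M$. Each case contradicts looseness.
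\end{proof}

\begin{lemma}\label{lem:corank}
Let $M_0=(E,r_0)$ be unhindered and $|r-r_0|\le k<\omega$. If $(W,I)$ is a wave of $M$ and $I$ is a matching of $M$, then $I\cup(E\sm W)$ has finite corank in both polymatroids.
\end{lemma}
\begin{proof}
Let $O=E\sm W$ and consider the $M_0$-matchings $F$ with $I\approx F\subseteq W$. One arises by deleting at most $k$ lines from $I$. Each has $M$-nullity at most $k$, so the wave inequalities give $r(F\cup O)-r(I\cup O)\le|F|-|I|\le k$. Hence some $F$ maximizes $r_0(F\cup O)$, and then $F\cup O$ is spanning in $M_0$ by Lemma~\ref{lem:exchange}.
\end{proof}

\begin{definition}
A finite set $Z$ is \emph{robust} in $M$ if there are a matching $J$ over $Z$ and a set $E'$ such that $J\cup E'$ is spanning and every polymatroid between $(M/J)\res E'$ and $(M/(J\cup Z))\res E'$ is unhindered.
\end{definition}

If $M$ has a robust set, then it is good, and if it is good, then $\emptyset$ is robust.

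\begin{proposition}\label{prop:robust}
If $M$ is good and $Z$ is finite, then there is a finite matching $\Psi$ such that $Z$ is robust in $M/\Psi$.
\end{proposition}
\begin{proof}
We prove the following by induction on $k$. \emph{If $M$ is unhindered and $M''=(E,r'')$ is a quotient with $r-r''\le k$, then there are a matching $J$ of $M$ and a set $E'$ such that $J\cup E'$ is spanning in $M$ and everything between $(M/J)\res E'$ and $(M''/J)\res E'$ is unhindered.} This suffices. Apply it to the unhindered polymatroid witnessing goodness and the quotient obtained by also contracting $Z$. Then let $\Psi$ be a root of $Z$ in the union of the two matchings.

We may assume that some $M'$ between $M$ and $M''$ has a hindrance $(T,I_T)$. Extend it to a maximal wave $(W,I_0)$ of $M'$. Next take a maximal wave of $(M/I_0)\res(E\sm W)$, whose rank function is within $k$ of that of the loose polymatroid $(M'/I_0)\res(E\sm W)$. By two applications of Lemma~\ref{lem:corank}, we obtain a matching $J$ of $M$ and a set $O\subseteq E\sm(T\cup J)$ such that
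\[
J\cap T\approx I_T,\qquad (M/J)\res O\text{ is loose},\qquad J\cup O\text{ has finite corank in }M.
\]
If the corank is positive, apply Lemma~\ref{lem:exchange}(i). The corank drops, and the new polymatroid on $O$ is unhindered by Lemma~\ref{lem:adjacent}. Passing to the remainder of one of its maximal waves restores looseness and keeps the corank. So we may assume that $J\cup O$ is spanning.

Now $(J\cap T)\cup(E\sm T)$ is spanning in $M'$, so $J$ is not a matching of $M'$ by \eqref{eq:wave}. Thus $r-r''\ge1$ on all large finite subsets of $J$. The rank functions of $(M/J)\res O$ and $(M''/J)\res O$ therefore differ by at most $k-1$, and the induction hypothesis applies.
\end{proof}

\subsection{Spanning a finite set}\label{ss:finite}

\begin{proposition}\label{prop:finite}
Let $M$ be unhindered, $J$ a matching and $Z^*$ a finite set. Then some matching $F\approx J$ spans $J\cup Z^*$.
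\end{proposition}

From a counterexample we shall build a tight family by transfinite recursion. At limit steps some lines are discarded, and we need to remember what they spanned. A \emph{virtual rank} on an $\approx$-class is an integer-valued function $\rho$ whose increments $\rho(G+e)-\rho(G)$ lie between $0$ and $r(e\mid G)$ and decrease as $G$ grows. A set $G$ \emph{covers} $e$ if this increment is $0$. It covers a set if it covers all its lines. Covering is transitive within the class.

A member $G$ of the class is \emph{economical} if no member covering it has smaller nullity. If $S$ covers an economical set, then it has a cover of minimum nullity, and such covers are economical.

Let $G$ be economical and $m$ dependent in $G$. Then $G-m$ does not cover $m$, so $\rho(G)-\rho(G-m)=r(m\mid G-m)=1$. If $e$ is covered by $G$ but not by $G-m$, we call $(m,e)$ an \emph{exchange} of $G$; we allow $e=m$. Its result $G-m+e$ covers the same lines as $G$ and has the same nullity. So it is economical, and $(e,m)$ is one of its exchanges. Write $G\sim G'$ if a finite sequence of exchanges leads from $G$ to $G'$. Let $T(G)$ be the set of lines that are dependent in some $G'\sim G$.

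An economical set $G'$ \emph{continues} $G$ if it covers $G$ and every sequence of exchanges applicable to $G$ is applicable to $G'$. This relation is transitive. It implies $T(G)\subseteq T(G')$ and $G'\cap T(G)=G\cap T(G)$.

\begin{lemma}\label{lem:stable}
If $G$ and $G'$ are economical and $G'$ covers $G$, then some $G''\sim G'$ continues $G$ and includes $D=(G\cap G')\sm T(G)$.
\end{lemma}
\begin{proof}
Consider the pairs $(A,B)$ with $A\sim G$ and $D\subseteq B\sim G'$. Note that $D\subseteq A$. Call a pair \emph{closest} if $|A\sm B|$ is minimum.

First we show that in a closest pair every dependent line of $A$ is a dependent line of $B$. Let $B_0$ be a minimal cover of $A$ with $A\cap B\subseteq B_0\subseteq B$. Suppose $m\in B_0\sm A$ is dependent in $B_0$. Some $e\in A$ is not covered by $B_0-m$, and then $B_0-m+e$ covers $m$. As $B-m$ does not cover $m$, it does not cover $e$. So the exchange $(m,e)$ brings $B$ closer to $A$, which is impossible. Hence $n(A\cap B)=n(B_0)\ge n(A)$. The lines of $A\sm B$ are therefore free in $A$, as required.

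Now let $(m,e)$ be an exchange of $A$, and suppose $B-m$ covers $e$. Since $A-m+e$ covers $m$, some $m'\in A\sm B$ is not covered by $B-m$. Then $(A,B-m+m')$ is a closest pair whose second set omits $m$, contrary to the first part. So $(m,e)$ is an exchange of $B$, and applying it to both sets gives another closest pair. Every sequence of exchanges thus carries over. Apply one that leads from $A$ to $G$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
A \emph{stage} is a triple $(X,I,\rho)$ such that $I$ is economical for the virtual rank $\rho$, the set $I\sm X=J\sm X$ is a matching over $X$, $I$ covers $X$, and $I\cap X\subseteq T(I)$. We start with $(\emptyset,J,r)$. We construct stages with increasing sets $X$, so that a sequence of exchanges applicable at one stage is applicable at all later ones.

Both steps of the recursion use the following limit. Let $(G_\alpha,\rho_\alpha)$ be a sequence of limit length, and let each line of a set $I'$ belong to all late $G_\alpha$. For finite $P$ put $P^+=P\sm I'$, $P^-=P\cap I'$ and $G_\alpha^P=(G_\alpha\sm P^-)\cup P^+$. Using an ultrafilter that contains all final segments, define
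\begin{equation}\label{eq:lim}
\rho'(I'\sd P)=\lim\bigl(\rho_\alpha(G_\alpha^P)-\rho_\alpha(G_\alpha)\bigr).
\end{equation}
This is a virtual rank. If $I'$ is not economical for it, then for some $P$,
\begin{equation}\label{eq:bad}
G_\alpha^P\text{ covers }G_\alpha\text{ for most }\alpha,\qquad n(P^+\mid I'\sm P^-)<n(P^-\mid I'\sm P^-).
\end{equation}
If $I'$ is economical and agrees with each $G_\alpha$ on $T(G_\alpha)$, then a sequence of exchanges applicable to all late $G_\alpha$ is applicable to $I'$. Indeed, the covering relations pass to the limit, and dependence is witnessed inside $T(G_\alpha)$.

\smallskip
\emph{Successor step.} Let $(X,I,\rho)$ be a stage. By Lemma~\ref{lem:stable}, every economical set has a continuation covering any given finite set. By bookkeeping we find $G_0=I,G_1,\dots$, each continuing the previous one, and a countable set $Y$ containing a prescribed line and including every $G_i\sd I$. With $K_i=G_i\cap T(G_i)$, we arrange that:
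\begin{enumerate}[label=(\roman*)]
\item every line of $Y$ is covered by some $G_i$;
\item $J\sm(X\cup Y)$ is a matching over $X\cup Y$;
\item for each finite $Z\subseteq Y$ and all large $i$, no continuation $G$ of $G_i$ satisfies $r(Z\mid G\cap T(G))<r(Z\mid K_i)$.
\end{enumerate}
For (ii), close $Y$ under taking roots in $J$ over $X$. Let $D_i=(G_i\cap Y)\sm K_i$. The sets $G_i\sm D_i$ increase; let $I'$ be their union and define $\rho'$ by \eqref{eq:lim}. Then $(X\cup Y,I',\rho')$ is the next stage, once we show that $I'$ is economical.

Suppose $P$ satisfies \eqref{eq:bad}. Let $U$ be the union of $P$ and a root of $P$ in $J$ over $X\cup Y$. By (ii), the lines of $J\sm(X\cup Y\cup U)$ are free in $J\cup X\cup Y\cup P$. Let $Z$ be a root of $U$ in $Y$ over $K_0$, and fix a large $i$ for which $S=G_i^P$ covers $G_i$.

Among the covers of $S$ of minimum nullity, choose $G'$ with $|G'\sm S|$ minimal. The lines of $G'\sm S$ are free in $G'$, since a dependent one could be exchanged for a line of $S$. Let $D$ be the set of dependent lines of $G'$ in $D_i\sm P$. If $D=\emptyset$, then for $B=(G'\cap S)\sm P^+\subseteq G_i\sm P$ we have
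\begin{align*}
n(G')-n(B)=n(G'\cap P^+\mid B\sm D_i)&\le n(P^+\mid I'\sm P^-)\\
&<n(P^-\mid I'\sm P^-)\le n(G_i)-n(B).
\end{align*}
This is impossible because $G_i$ is economical. So $D\ne\emptyset$.

The other dependent lines of $G'$ lie in $K\cup U$, where $K=K_0\cup(K_i\cap Y)$; here we use $I\cap X\subseteq K_0$. Thus $D$ is not a matching over $K\cup U$. Since $D\perp_{K\cup Z}U$, it is not a matching over $K_i\cup Z$. It is a matching over $K_i$, because its lines are free in $G_i$. Therefore $r(Z\mid K_i\cup D)<r(Z\mid K_i)$. Lemma~\ref{lem:stable} gives a continuation $G''\sim G'$ of $G_i$ with $K_i\cup D\subseteq G''\cap T(G'')$, contrary to (iii).

\smallskip
\emph{Limit step.} Given stages $(X_\alpha,G_\alpha,\rho_\alpha)$, let $X=\bigcup X_\alpha$ and $I'=(J\sm X)\cup\bigcup(G_\alpha\cap X_\alpha)$, and define $\rho'$ by \eqref{eq:lim}. Suppose $P$ satisfies \eqref{eq:bad}, and let $B$ be a root of $P$ in $J\cup X$. Once $(B\cup P)\cap X\subseteq X_\alpha$, the lines of $G_\alpha\sm I'\subseteq(J\cap X)\sm X_\alpha$ are free in $G_\alpha\cup P$. So for all late $\alpha$,
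\[
n(P^+\mid G_\alpha\sm P^-)\le n(P^+\mid I'\sm P^-)<n(P^-\mid I'\sm P^-)\le n(P^-\mid G_\alpha\sm P^-).
\]
Then $n(G_\alpha^P)<n(G_\alpha)$, a contradiction. Hence $(X,I',\rho')$ is a stage.

\smallskip
In the very first step let $G_1$ cover $J\cup Z^*$. If the proposition fails, $G_1$ is not a matching, so $T(G_1)\ne\emptyset$. Eventually we reach a stage $(E,I,\rho)$, and $T(I)\neq\emptyset$. Let $\CC$ consist of all $G\sim I$ and all $G-m$ with $m$ dependent in such a $G$. These are subsets of $T(I)$. At $G$ the movable lines are the dependent ones, so \ref{T2} holds. At $G-m$ they are the lines that $G-m$ does not cover. Such a line has positive $\rho$-increment over $G-m$ together with any finitely many covered lines, so \ref{T1} holds. By Lemma~\ref{lem:tight}, $M$ has a hindrance, a contradiction.
\end{proof}

\subsection{The popularity polymatroid}\label{ss:pop}

\begin{proposition}\label{prop:model}
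If $M$ is good and $N$ is an approachable model with $M\in N$, then $M/(N\cap E)$ is good.
\end{proposition}

For a regular uncountable $\mu$ and $E\neq\emptyset$, let $\mathbb P$ be the poset of functions from ordinals below $\mu$ to $E$, ordered by extension. It adds a surjection $g\colon\mu\to E$. It adds no new sequences of length less than $\mu$ of objects from the ground model $\mathbf V$.

\begin{lemma}\label{lem:pop}
If $M$ is loose, then $\mathbb P$ forces that the set of $\alpha<\mu$ for which $M/g[\alpha]$ is not good in $\mathbf V$ is non-stationary.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:model} from Lemma~\ref{lem:pop}]
Take $J,E'\in N$ witnessing goodness with $(M/J)\res E'$ loose. The set $N\cap E$ is closed for $J$ and for $J\cup E'$, so it suffices to treat $(M/J)\res E'$. Thus assume that $M$ is loose and $E\ne\emptyset$.

Let $\mu=\mu(N)$, and let $\dot C\in N$ name a club that avoids the set in the lemma. Let $(N_\beta)$ witness approachability. Using a well-order of $\mathbb P$ from $N$, let $p_\beta$ be the least condition that extends the earlier ones and lies in every dense open set belonging to $N_\beta$. Each $p_\beta$ is in $N$. By density, $p=\bigcup p_\beta$ has domain $N\cap\mu$ and range $N\cap E$, and forces $\dot C$ to be unbounded in $N\cap\mu$. So $p$ forces $N\cap\mu\in\dot C$, and $M/(N\cap E)$ is good.
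\end{proof}

The rest of this subsection proves Lemma~\ref{lem:pop}. We work in $\mathbf V[g]$, put $X_\alpha=g[\alpha]$, and suppose that the set $\Sigma$ in the lemma is stationary. We shall find a nonempty wave of $M$ that belongs to $\mathbf V$. Being a wave is absolute, so this is a contradiction.

For any set $S$, club many $X_\alpha$ are closed for $S$. Thinning out the chain continuously as we go, we choose maximal waves $(W_\alpha,I_\alpha)$ of $M/X_\alpha$, each in the sense of $\mathbf V$, that extend $(W_\beta,I_\beta\sm X_\alpha)$ for all $\beta<\alpha$. This is possible by Lemmas~\ref{lem:closed}(b) and~\ref{lem:waves}. Let $I=\bigcup I_\alpha$. Then $(I\cap W_\alpha)\sm X_\alpha=I_\alpha$. Moreover, $(I\cap X_{\beta+1})\sm X_\beta\subseteq I_\beta$ for all $\beta$, so $I\sm X_\alpha$ is a matching over $X_\alpha$.

For $\gamma\in\Sigma$, the wave $(W_\gamma,I_\gamma)$ is a hindrance of $M/X_\gamma$. By Lemma~\ref{lem:exchange}, $M/X_\gamma$ has a simple tight family $\CC_\gamma\in\mathbf V$ on some $R_\gamma\subseteq E\sm X_\gamma$, with $I\cap R_\gamma\in\CC_\gamma$. We call the circuits of its upper members \emph{$\gamma$-circuits}.

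For a finite set $Z$, a \emph{$Z$-chain} is a possibly empty finite sequence $C_1,\dots,C_k$ with \emph{indices} $\gamma_1<\dots<\gamma_k$ from $\Sigma$, such that $C_i$ is a $\gamma_i$-circuit, $Z$ is a root of $C_i$ in $X_{\gamma_i}$, and $C_i\subseteq X_{\gamma_{i+1}}$ for $i<k$. In rank formulas we identify a chain with its union. If $Z\subseteq X_\alpha$ and all indices are at least $\alpha$, then the chain is skew to $X_\alpha$ over $Z$.

For a club $D$, take the minimum of $r(Z\mid\vec C)$ over the $Z$-chains $\vec C$ with indices in $D$. Let $k(Z)$ be the largest of these minima, attained by $D_Z$. Intersecting $\Sigma$ with a club, we may assume that $\gamma\in D_Z$ whenever $\gamma\in\Sigma$ and $Z\subseteq X_\gamma$. Now every $Z$-chain satisfies $r(Z\mid\vec C)\ge k(Z)$, and we call it \emph{full} if equality holds. Every club contains the indices of a full $Z$-chain.

Let $A$ be finite, $\vec C$ a full $Z$-chain, and $\vec C'$ a $Z$-chain with sufficiently large indices. Their concatenation is a $Z$-chain, so $\vec C'\perp_{\vec C}Z$. As also $\vec C'\perp_ZA\cup\vec C$, we get
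\begin{equation}\label{eq:full}
r(A\mid\vec C\cup\vec C')=r(A\mid\vec C).
\end{equation}
If $\vec C'$ is full too and $\vec C\perp_ZA$, the same argument gives $r(A\mid\vec C\cup\vec C')=r(A\mid\vec C')$. So $r(A\mid\vec C)$ has the same value $r_Z(A)$ for all full $Z$-chains with sufficiently large indices. If $Z\subseteq Z'$, then $Z$-chains with large indices are $Z'$-chains, so $r_{Z'}\le r_Z$ by \eqref{eq:full}.

For each $\gamma$-circuit, fix a walk in $\CC_\gamma$ from $I\cap R_\gamma$ to an upper member with that circuit. Its \emph{support} is the union of the circuits met on the walk. The support is finite and contains all lines moved. Choose recursively, for $\xi<\mu$, increasing $\gamma_\xi\in\Sigma$ and $\gamma_\xi$-circuits $C_\xi$ with supports $K_\xi\subseteq X_{\gamma_{\xi+1}}$. We do this so that, for every finite $Z$, full $Z$-chains occur unboundedly often as runs of consecutive terms. The condition on supports is met by taking the indices from a suitable club. Fix a limit $\delta<\mu$ such that $\gamma_\xi<\delta$ for $\xi<\delta$, and every finite $Z\subseteq X_\delta$ has infinitely many such runs below $\delta$.

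The \emph{popularity polymatroid} $L=(E,r_L)$ is defined by letting $r_L(A)$ be the value of $r_Z(A)$ for all sufficiently large finite $Z\subseteq X_\delta$. It is a quotient of $M$.

\begin{claim}\label{clm:L}
For $\gamma\in\Sigma\cap\delta$, the family $\CC_\gamma$ is tight in $L$.
\end{claim}
\begin{proof}
For \ref{T2}, let $C$ be a $\gamma$-circuit with root $Z$ in $X_\gamma$, and let $\vec C$ be a full $Z$-chain with large indices. Prefixing $C$ gives a $Z$-chain, so $C\perp_{\vec C}Z$. For $m\in C$ it follows that $r_L(m\mid C-m)\le r(m\mid(C-m)\cup\vec C\cup Z)\le1$.

For \ref{T1}, let $F$ be a lower member and $H=F\cup(E\sm R_\gamma)$. We must show that a line $e$ not spanned by $H$ in $M$ is not spanned by it in $L$. Consider the $j\in\Sigma$ above $\gamma$ for which $X_j$ is closed for $H$ and includes $F\sd(I\cap R_\gamma)$. We claim that for every such $j$ and every $j$-circuit $C$,
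\begin{equation}\label{eq:harmless}
r(C\mid H\cap X_j)=r(C\mid X_j).
\end{equation}
Otherwise $C$ is a matching over $S=H\cap X_j$. Let $I'=I\sm X_j$, and let $(I\cap R_j)\sd P$ be an upper member with circuit $C$. In $M/X_j$, the set $I'\sd P$ has the same $\varphi$-value as $I'$ and one more line. So it has nullity one there, and its lines outside $C$ are free. Hence $I'\sd P$ is a matching over $S$, and
\[
\varphi(S\cup(I'\sd P))=\varphi(S\cup I')+1.
\]
Note that $(S\cup I')\cap R_\gamma=F$ and $X_\gamma\subseteq S$. Apply Lemma~\ref{lem:closed}(a) to the wave $(R_\gamma,F)$ of $M/X_\gamma$ and a sufficiently large finite subset of $X_j$, obtaining $D$. Since $(R_\gamma,F)$ and $(R_\gamma,F\cup D)$ are both waves of $M/X_\gamma$,
\[
\varphi\bigl(S\cup D\cup(I'\sd(P\sm R_\gamma))\bigr)\ge\varphi(S\cup(I'\sd P))=\varphi(S\cup D\cup I')+1.
\]
By the choice of $D$, replacing $I'$ by $I'\sd(P\sm R_\gamma)$ then increases $\varphi$ in $M/X_j$ as well. But $(R_j,I\cap R_j)$ is a wave of $M/X_j$. This proves \eqref{eq:harmless}.

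Now fix a finite $Z$, and a finite $H_0\subseteq H$ that is a root of $Z$ in $H$. Take a full $Z$-chain whose indices $j$ are large and as above. Each of its circuits $C$ satisfies $H\cap X_j\perp_{H_0}Z\cup C$, so $r(C\mid H_0)=r(C\mid X_j)$ by \eqref{eq:harmless}. The chain is therefore skew to $e$ over $H_0$, and $r_Z(e\mid H_0)=r(e\mid H_0)\ge1$. Since $Z$ and then $H_0$ can be arbitrarily large, $r_L(e\mid H)\ge1$.
\end{proof}

Let $R=\bigcup_{\xi<\delta}R_{\gamma_\xi}$, and let $P_\xi\subseteq K_\xi$ be the symmetric difference of the two ends of the walk for $C_\xi$. The sets $K_\xi$ are pairwise disjoint. For $\xi\le\delta$ put $J_\xi=(I\cap R)\sd\bigcup_{\eta<\xi}P_\eta$.

\begin{claim}
For every $\xi\le\delta$, the pair $(R,J_\xi)$ is a wave of $L$.
\end{claim}
\begin{proof}
By Claim~\ref{clm:L} and Lemma~\ref{lem:tight}, $(R_{\gamma_\eta},F)$ is a wave of $L$ for all $\eta<\delta$ and $F\in\CC_{\gamma_\eta}$. For $\xi=0$, undo a finite change in one $R_{\gamma_\eta}$ after another. For the successor step, note that $J_\xi$ and $I$ agree on $R_{\gamma_\xi}$. So passing to $J_{\xi+1}$ does not change $\varphi_L$ in any context.

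Let $\xi$ be a limit. Fix finite sets $P\subseteq R$ and $Y\subseteq E\sm R$. Put $U=P\cup Y$, $P^+=P\sm J_\xi$, $P^-=P\cap J_\xi$ and $B_\eta=(J_\eta\sm P)\cup Y$. For large $\eta<\xi$, the sets $J_\eta$ and $J_\xi$ agree on $P$, and $r_L(P^-\mid B_\xi)\ge r_L(P^-\mid B_\eta)$. So the wave inequality passes to the limit once we show, for large $\eta$, that
\begin{equation}\label{eq:conv}
r_L(P^+\mid B_\xi)\le r_L(P^+\mid B_\eta).
\end{equation}

Let $X=\bigcup_{\eta<\xi}X_{\gamma_\eta}$, and let $S_0$ be a root of $U$ in $X\cup I$ with respect to $L$. Consider only those $\eta$ with $(S_0\cup U)\cap X\subseteq X_{\gamma_\eta}$. Suppose the walk for $C_\eta$ passes from $G$ to $G-m$, and let $T=(G-m)\cup X_{\gamma_\eta}\cup(I\sm R_{\gamma_\eta})$. Then $S_0\subseteq T$ and $T+m\subseteq X\cup I$. Hence $r_L(m\mid T\cup U)=r_L(m\mid T)\ge1$ by \ref{T1}. On the other hand, $m$ has $L$-rank at most $1$ over the rest of the circuit of $G$. So removing $m$ from a subset of $(T+m)\cup U$ that includes this circuit does not change the $L$-rank of $P^+$ over that subset.

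Given a finite $S\subseteq B_\eta$, add $K_\eta\cap B_\eta$ to it and follow the walk. We obtain a finite $S'\subseteq B_{\eta+1}$ with $S\sd S'\subseteq K_\eta$ and $r_L(P^+\mid S')\le r_L(P^+\mid S)$. A finite set witnessing the right side of \eqref{eq:conv} meets only finitely many $P_{\eta'}$ with $\eta\le\eta'<\xi$. Treating these in increasing order turns it into a subset of $B_\xi$, which proves \eqref{eq:conv}.
\end{proof}

The set $J_\delta$ includes every $C_\xi$ with $\xi<\delta$. So if $J_\delta\sm B$ is finite, then $B$ includes a full $Z$-chain for every finite $Z\subseteq X_\delta$, and $r_L(A\mid B)=r(A\mid B)$ by \eqref{eq:full}. Therefore $(R,J_\delta)$ is a wave of $M$. It is defined from a sequence of fewer than $\mu$ objects of $\mathbf V$, so it belongs to $\mathbf V$. This proves Lemma~\ref{lem:pop}.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Let $M$ be good. For a set $U$ of lines and a model $N$, we abbreviate $U\cup(N\cap E)$ to $U\cup N$.

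\subsection{Resolutions}

A \emph{resolution from} $V\subseteq E$ is a sequence $(N_\xi:0<\xi\le\eta)$ of approachable models, together with increasing sets $V_\xi\subseteq E$, where $V_0=V$ and $N_0=\emptyset$, such that:
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} for each $\xi>0$ there are cofinally many $\zeta<\xi$ with $V_\zeta,N_\zeta\in N_\xi$ and $V_\xi=V_\zeta\cup N_\xi$ (for successor $\xi$, this means that $\zeta=\xi-1$ works);
\item $N_\xi$ is countable for successor $\xi$, and $V_\xi=\bigcup_{\zeta<\xi}V_\zeta$ for limit $\xi$.
\end{enumerate}

\begin{lemma}\label{lem:res}
Let $V\subseteq E$, $p\in\HH$ and $h\colon\HH^{<\omega}\to\HH$, and let $\mu$ be regular with $\omega_1\le\mu\le\kappa^+$. There is a resolution from $V$ whose models contain $p$ and are closed under $h$, whose last model has type $\mu$, and whose other models are subsets of the last one and have smaller types.
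\end{lemma}
\begin{proof}
We call this a resolution \emph{of type} $\mu$, and use induction on $\mu$. For $\omega_1$, take one countable model.

Let $\mu=\lambda^+$ with $\lambda$ uncountable. At step $\beta<\lambda$, append a resolution of type $(|\beta|+\aleph_0)^+$ from the current set. Its parameter consists of $p,\lambda,\beta$ and everything constructed so far. Call its last model $Q_{\beta+1}$. On reaching a limit $\beta\le\lambda$, first append $Q_\beta=\bigcup_{0<\gamma<\beta}Q_\gamma$. These models increase by \eqref{eq:sub}. For limit $\beta$, the set $Q_\beta$ includes $\beta$ and is an approachable model of size $|\beta|$. It contains $\lambda$, so its type is at most $\lambda$ if $\beta<\lambda$, and is $\lambda^+$ if $\beta=\lambda$.

If $\mu$ is a limit cardinal, proceed in the same way for $\omega$ steps, with $\mu$ among the parameters. Give $Q_{i+1}$ a type below $\mu$ and above $\sup(Q_i\cap\mu)$. Then $Q_\omega\cap\mu$ is an ordinal, so $Q_\omega$ has type $\mu$.
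\end{proof}

\subsection{Layerings}

\begin{definition}
Let $U\subseteq E$ and let $\Phi\subseteq E$ be finite. A \emph{layering of $\Phi$ over $U$} is a sequence of \emph{layers} $(N_j,\Psi_j,Z_j)$, $1\le j\le k$, with the following properties. The $N_j$ are models, the \emph{cuts} $U_0=U$, $U_j=U_{j-1}\cup N_j$ end with $U_k=E$, and:
\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} $U_{j-1}\in N_j$, and $N_{j-1}\in N_j$ if $j>1$;
\item\label{L2} $\Psi_j$ and $Z_j$ are finite subsets of $N_j\cap E$, both empty if $N_j$ is uncountable, and $Z_j$ is robust in $M/(U_{j-1}\cup\Psi_j)$;
\item\label{L3} $U_{j-1}\cup\Phi$ spans $\Psi_j$, and $\Phi$ is skew to $U_j$ over $U_{j-1}\cup\Psi_j\cup Z_j$.
\end{enumerate}
\end{definition}

A layer is \emph{trivial} if $\Psi_j=Z_j=\emptyset$. Then \ref{L2} and \ref{L3} say that $M/U_{j-1}$ is good and $\Phi\perp_{U_{j-1}}U_j$. By \ref{L1} and \eqref{eq:sub}, a model whose type exceeds all earlier types contains all earlier models, both as elements and as subsets.

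\begin{lemma}\label{lem:ref}
Let $J,E'$ witness that $M/V$ is good. Take a resolution from $V$ with $V_\eta=E$ whose models contain $M,V,J,E'$. Then there is a matching $I$ over $V$, with $J\subseteq I\subseteq J\cup E'$, that has the following property.

Suppose that $F\approx I$, that $V\cup F$ spans $I$, and that $Y_0\subseteq F$ is finite. Then some finite $Y$ with $Y_0\subseteq Y\subseteq F$ has a layering over $V$ in which all $\Psi_j\subseteq I$. Its models form a subsequence of the resolution that starts with $N_1$ and contains any prescribed finitely many terms.
\end{lemma}
\begin{proof}
Let $M_\xi=(M/(V_\xi\cup J))\res E'$. For $\zeta<\xi$ as in \ref{R1}, closedness gives $M_\xi=M_\zeta/(N_\xi\cap E')$. By induction and Proposition~\ref{prop:model}, each $M_\xi$ is good and $J\sm V_\xi$ is a matching over $V_\xi$. So each $M/V_\xi$ is good.

Fix $\xi<\eta$ and enumerate $N_{\xi+1}\cap E'$. Apply Proposition~\ref{prop:robust} repeatedly inside $N_{\xi+1}$. We get increasing finite matchings $\Psi^i\subseteq N_{\xi+1}$ of $M_\xi$ such that the set $Z^i$ of the first $i$ lines is robust in $M_\xi/\Psi^i$. Let $I$ be the union of $J$ and all these matchings, for all $\xi<\eta$. It is a matching over $V$.

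For every finite $Z\subseteq N_{\xi+1}\cap E$ there is a finite $\Psi\subseteq I\cap N_{\xi+1}$ such that $Z$ is robust in $M/(V_\xi\cup\Psi)$. To see this, choose $i$ so that $V_\xi\cup J\cup Z^i$ spans $Z$. Let $\Psi$ be the union of $\Psi^i$ and a root, chosen in $N_{\xi+1}$, of $Z\cup\Psi^i$ in $J$ over $V_\xi$. Then add $J\sm(V_\xi\cup\Psi)$ to the matching that witnesses the robustness of $Z^i$.

Now start with a finite $Y$ between $Y_0$ and $F$ such that $V\cup Y$ spans $I\sm F$, and build the layers downwards from $\xi=\eta$. If $\xi=\zeta+1$, let $Z$ be a root of $Y$ in $N_\xi\cap E$ over $V_\zeta$, and choose $\Psi$ as above. Use the layer $(N_\xi,\Psi,Z)$, add $\Psi\cap F$ to $Y$, and continue at $\zeta$. The added lines lie in $V_\xi$, so the higher layers are unaffected. If $\xi$ is a limit, choose $\zeta>0$ as in \ref{R1}, so large that $Y\perp_{V_\zeta}V_\xi$ and no prescribed term is skipped. Use a trivial layer with model $N_\xi$ and continue at $\zeta$. The ordinals decrease, so the process ends.
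\end{proof}

\subsection{A key lemma}

Fix a regular $\Theta>2^{|\HH|}$. By recursion on the regular cardinals $\nu$ with $\omega_1\le\nu\le\kappa^+$, choose functions $f_\nu\colon\HH^{<\omega}\to\HH$ with the following property. Every model $N$ closed under $f_\nu$ equals $N^*\cap\HH$ for some $N^*\prec H(\Theta)$ that contains $\HH$, $M$ and $(f_{\nu'}:\nu'<\nu)$. It suffices to let $f_\nu$ code the Skolem terms of $H(\Theta)$ with these constants. A model $N$ is \emph{correct} if it is closed under $f_{\mu(N)}$. Thus a correct model can refer to correctness for smaller types.

\begin{lemma}\label{lem:key}
Let $\LL$ be a layering of $\Phi$ over $U$ with correct models. Let its first layer be $(N,\Psi,Z)$, with $N$ countable, and let $Z^*\subseteq N\cap E$ be finite. Then there is a finite matching $Y$ over $U\cup\Phi$ such that $U\cup\Phi\cup Y$ spans $Z^*$, and $\Phi\cup Y$ has a layering over $U$ with the same first model in which all models are correct.
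\end{lemma}

The plan is to produce many copies of a counterexample. In the limit they act on $M$ as a quotient to which the robustness of $Z$ applies. We find $Y$ in this quotient and then interleave its layers with those of one copy.

\begin{proof}
\emph{Step 1: copies.} Consider triples $(\LL',\Phi',g)$, where $\LL'$ is a layering of $\Phi'$ over $U$ whose first layer consists of a countable model and the sets $\Psi,Z$, and $g=(g_\nu)$ is a family of functions like $f=(f_\nu)$. Call such a triple a \emph{counterexample} if the conclusion of the lemma fails for $\LL',\Phi'$ when ``$N'$ is correct'' is replaced by ``$N'$ occurs in $\LL'$ or is closed under $g_{\mu(N')}$''. This notion is definable in $H(\Theta)$ from $\HH,\kappa,M,U,\Psi,Z,Z^*$. Suppose that $(\LL,\Phi,f)$ is a counterexample.

Divide $\LL$ into segments $S_0,\dots,S_s$, starting a new segment at each model whose type exceeds all earlier types. Let $K_t$ be the first model of $S_t$ and $\mu_t$ its type. Put
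\[
b_t=(S_t,\ (f_\nu:\mu_t\le\nu<\mu_{t+1}),\ \mu_{t+1})\quad(t<s),\qquad b_s=(S_s,\ (f_\nu:\nu\ge\mu_s),\ \Phi).
\]
The structure $K_t^*$ contains the parameters above and $b_0,\dots,b_{t-1}$. We claim that
\[
\forall x_0\in\HH\ \exists b'_0\ \cdots\ \forall x_s\in\HH\ \exists b'_s:
\]
the $b'_t$ arise in this way from a counterexample, and each $x_t$ belongs to the first model of its $t$-th segment. Indeed, by downward induction on $t$, the part of the statement starting at $\forall x_t$ holds for $b_0,\dots,b_{t-1}$. For each $x_t\in K_t$ the actual $b_t$ is a witness, so this part holds in $K_t^*$, and hence in $H(\Theta)$.

Fix choice functions for the existential quantifiers. Every $u=(x_0,\dots,x_s)$ now gives a counterexample $(\LL^u,\Phi^u,g^u)$, whose part $b^u_t$ depends only on $x_0,\dots,x_t$. Let $h$ code the maps $(x_0,\dots,x_t)\mapsto S_t^u$ and $(x_0,\dots,x_t,\nu,\vec y\,)\mapsto g^u_\nu(\vec y\,)$, the latter for the indices $\nu$ of the functions in $b_t^u$.

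\smallskip
\emph{Step 2: a resolution.} Let $J,E'$ witness that $Z$ is robust in $M/(U\cup\Psi)$, and put $V=U\cup\Psi\cup Z$. Then $J,E'$ also witness that $M/V$ is good. We concatenate resolutions from Lemma~\ref{lem:res}, starting from $V$. All their models are closed under $h$ and contain $M,U,V,J,E'$ and the last models of the earlier pieces.

Start with a resolution of type $\nu_0=\omega_1$, consisting of one model $Q_0$. Once $Q_t$ is defined, let $x_t$ range over the finite subsets of $Q_t$, with an ultrafilter under which each element of $Q_t$ lies in most $x_t$. On sequences we use the product ultrafilter. The cardinal $\mu_t^u$ depends only on $x_0,\dots,x_{t-1}$, so we may define
\[
\nu_t=\text{the least regular cardinal $\nu$ with $\mu_t^u\le\nu$ for most $u$}.
\]
Then $\nu_t\ge\nu_{t-1}$, with strict inequality for $t=1$. If equality holds, put $Q_t=Q_{t-1}$. Otherwise append a resolution of type $\nu_t$, and let $Q_t$ be its last model.

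Let $Q^0,\dots,Q^q$ be the distinct models among the $Q_t$. The $i$-th \emph{group} of $\LL^u$ consists of the segments $S_t^u$ with $Q_t=Q^i$; let $K^i$ be its first model. For most $u$, the models of this group are elements of $Q^i$ by closure under $h$, and subsets of $Q^i$ by \eqref{eq:sub}. In particular, our resolution ends with $E$. Moreover,
\begin{equation}\label{eq:most}
\begin{gathered}
\text{given a finite $x\subseteq Q^i$ and a regular $\nu<\mu(Q^i)$,}\\
\text{most $u$ have $x\subseteq K^i$ and $\mu(K^i)>\nu$.}
\end{gathered}
\end{equation}

Every model $N'$ of the resolution is closed under $g^u_{\mu(N')}$ for most $u$. To see this, take the largest $t$ with $\nu_t\le\mu(N')$. For most $u$ the function $g^u_{\mu(N')}$ is part of $b_t^u$. The model $N'$ does not precede $Q_t$, so it includes $Q_t$ and contains $x_0,\dots,x_t$. Now use closure under $h$.

\smallskip
\emph{Step 3: the limit of the copies.} By \eqref{eq:most}, for most $u$ we have a chain
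\begin{equation}\label{eq:chain}
V\subseteq U\cup K^0\subseteq U\cup Q^0\subseteq U\cup K^1\subseteq U\cup Q^1\subseteq\dots\subseteq U\cup Q^q=E.
\end{equation}
In a step $S\subseteq S'$ that ends with some $U\cup K^i$, we have $\Phi^u\perp_SS'$. For $i=0$ this is \ref{L3}. For $i>0$ it holds because the layer of $K^i$ in $\LL^u$ is trivial. Now let $A$ be a finite set. For most $u$, each $K^i$ includes a root of $A$ in $Q^i\cap E$ over $U$. Then $A\perp_SS'$ in the remaining steps.

If $A\perp_{S'}\Phi^u$ and one of $A,\Phi^u$ is skew to $S'$ over $S$, then $A$ and $\Phi^u$ are skew over every set between $S$ and $S'$. Going down the chain, we conclude for most $u$ that
\begin{equation}\label{eq:skew}
A\perp_S\Phi^u\quad\text{for every $S$ between two consecutive terms of \eqref{eq:chain}.}
\end{equation}

Define a polymatroid $M^*$ on $E$ by $r^*(A)=\lim_u r(A\mid U\cup\Phi^u)$. It is a quotient of $M/(U\cup\Psi)$ by \ref{L3}, and $M^*/Z=M/V$ by \eqref{eq:skew}. By robustness, $(M^*/J)\res E'$ is unhindered.

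Take $I$ from Lemma~\ref{lem:ref}. It is a matching of $M^*$, and $J\cup E'$ is spanning in $M^*$. Apply Proposition~\ref{prop:finite} in $(M^*/J)\res E'$ to $I\sm J$ and a finite subset of $E'$ that spans $Z\cup Z^*$ in $M^*/J$. Adding $J$ back, we get an $M^*$-matching $F\approx I$ that spans $I\cup Z\cup Z^*$ in $M^*$. By Lemma~\ref{lem:ref}, there is a finite $Y\subseteq F$ that spans $(I\sm F)\cup Z\cup Z^*$ in $M^*$ and has a layering $\LL'$ over $V$ using all the $Q^i$. Let its first layer be $(Q^0,\Psi',Z')$. We may assume $\Psi'\cap F\subseteq Y$, so that $Y$ also spans $\Psi'$ in $M^*$.

For most $u$, then, $Y$ is a matching over $U\cup\Phi^u$, the set $U\cup\Phi^u\cup Y$ spans $\Psi\cup Z\cup\Psi'\cup Z^*$, and \eqref{eq:skew} holds for $A=Y$.

\smallskip
\emph{Step 4: interleaving.} Fix a $u$ with these properties, for which each model $N'$ of $\LL'$ is closed under $g^u_{\mu(N')}$. By \eqref{eq:most} we may also require the following. First, $\Psi'\cup Z'\subseteq K^0$. Second, for $i>0$ the model $K^i$ contains the model and the cut that precede $Q^i$ in $\LL'$, and its type exceeds the types of all models before $Q^i$ in $\LL'$.

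For each $i$, insert the $i$-th group of $\LL^u$ into $\LL'$ immediately before $Q^i$. Give $K^0$ the layer $(K^0,\Psi\cup Z\cup\Psi',Z')$, give $Q^0$ a trivial layer, and keep all other layers. We check that this is a layering of $\Phi^u\cup Y$ over $U$.

Each $K^i$ and each $Q^i$ includes all models before it in the new list. So the cut after any model is the same as in its original layering, and \ref{L1} holds by our choices.

Condition \ref{L2} needs checking only where the preceding cut has changed, and for $K^0$. For $K^0$ it is \ref{L2} for the first layer of $\LL'$. The cut before $K^i$, for $i>0$, precedes the trivial layer of $Q^i$ in $\LL'$. The cut before $Q^i$ either is $E$ or precedes the trivial layer of $K^{i+1}$ in $\LL^u$. So contracting any of these cuts gives a good polymatroid.

The spanning requirement of \ref{L3} is inherited, or was obtained in Step 3. The skewness requirement holds for $\Phi^u$ and for $Y$ separately. For $\Phi^u$, every layer other than the first is a layer of $\LL^u$, or lies within a trivial layer of $\LL^u$, or starts at the cut $E$. For $Y$, the layers of the $i$-th group and of $Q^i$ lie within the layer of $Q^i$ in $\LL'$; the latter is trivial for $i>0$, and $\Psi'\cup Z'\subseteq K^0$ takes care of $i=0$. The first layer inherits the requirement from both layerings. Finally, every layer lies within one step of \eqref{eq:chain}. By \eqref{eq:skew}, the ranks of $\Phi^u$ and $Y$ add over all the sets concerned, so the requirement holds for $\Phi^u\cup Y$.

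Thus $(\LL^u,\Phi^u,g^u)$ is not a counterexample, a contradiction.
\end{proof}

\begin{corollary}\label{cor:game}
Every good polymatroid has a nonempty family $\mathcal P$ of finite matchings such that, for every $\Phi\in\mathcal P$ and every line $e$, some member of $\mathcal P$ includes $\Phi$ and spans $e$.
\end{corollary}
\begin{proof}
Let $\mathcal P$ consist of the finite matchings that have a layering over $\emptyset$ with correct models. One trivial layer with a model of type $\kappa^+$ shows that $\emptyset\in\mathcal P$.

Given $\Phi\in\mathcal P$ with such a layering, we use induction on an $i$ for which $U_i\cup\Phi$ spans $e$. The case $i=0$ is clear. Otherwise choose a finite $Z^*\subseteq N_i\cap E$ such that $U_{i-1}\cup\Phi\cup Z^*$ spans $e$. If $N_i$ is uncountable, then by correctness it contains a correct countable model $N'$ that contains $U_{i-1}$, $Z^*$ and, if $i>1$, $N_{i-1}$. By Proposition~\ref{prop:model} we can insert a trivial layer with model $N'$ before $N_i$. So we may assume that $N_i$ is countable.

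Apply Lemma~\ref{lem:key} to the layers from the $i$-th onwards, with $U=U_{i-1}$. As $Y$ is a matching over $U_{i-1}\cup\Phi$, the first $i-1$ layers remain valid for $\Phi\cup Y$. So $\Phi\cup Y\in\mathcal P$, and $U_{i-1}\cup\Phi\cup Y$ spans $e$.
\end{proof}

\subsection{Construction of the matching}

\begin{proof}[Proof of Theorem~\ref{thm:hall}]
An unhindered $M$ is good. Take a resolution from $\emptyset$ of type $\kappa^+$ whose models contain $M$. Then $V_\eta=E$, and each $M/V_\xi$ is good by Proposition~\ref{prop:model}. For $\xi<\eta$, the countable model $N_{\xi+1}$ contains a family $\mathcal P$ as in Corollary~\ref{cor:game} for $M/V_\xi$. Go through the lines of $N_{\xi+1}$ and choose an increasing sequence in $\mathcal P\cap N_{\xi+1}$ that spans them one by one. Its union $J_\xi\subseteq V_{\xi+1}$ is a matching over $V_\xi$, and $V_\xi\cup J_\xi$ spans $V_{\xi+1}$. By induction, $\bigcup_{\zeta<\xi}J_\zeta$ is a matching that spans $V_\xi$. Take $\xi=\eta$.
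\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $M$ be any polymatroid, and take a maximal wave. Its remainder is loose, so it has a spanning matching by Theorem~\ref{thm:hall}. Since $\varphi=(r-n)/2$, a spanning matching forms a wave together with the whole ground set. By Lemma~\ref{lem:waves}(a), $M$ has a wave $(E,I)$ in which $I$ is a matching. Thus $|F\sm I|\le|I\sm F|$ for every matching $F\approx I$.

Let $F$ be an arbitrary matching. If $I\sm F$ is finite, apply this to $F\cap I$ together with finite subsets of $F\sm I$. If $I\sm F$ is infinite, let $F_0\subseteq F$ have size at most $|I\sm F|$ and include a root in $F$ of every finite subset of $I\sm F$. Then $F\sm F_0$ is a matching over $F_0\cup(I\sm F)$. A line of $F\sm(F_0\cup I)$ could therefore be added to $I$, which is impossible. Hence $F\sm I\subseteq F_0$, and $I$ is strongly maximal.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:MIC}]
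Let $I$ be a strongly maximal matching of $(E,r_{M_1}+r_{M_2})$. We need a partition in which every $e\notin I$ meets the following requirement: if $e\in E_i$, then $e$ has a fundamental circuit on $I$ in $M_i$, and this circuit lies in $E_i$. Each requirement concerns finitely many elements, so by compactness it suffices to meet finitely many of them. Let $U$ be a finite set containing the elements concerned. Then $I\cap U$ is a largest common independent set of the two matroids $(M_i/(I\sm U))\res U$. By Edmonds' intersection theorem \cite{E}, there is a partition $U=U_1\cup U_2$ such that $I\cap U_i$ spans $U_i$ in the $i$-th of them. This partition meets the given requirements.
\end{proof}

\end{document}
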